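\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lthm}{Theorem}
\newtheorem{corl}[lthm]{Corollary}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\e}{\varepsilon}
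\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Modular symbols with a fixed denominator]{Residual Equidistribution of Modular Symbols with a Fixed Denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur and Rubin conjectured that the modular symbols $[a/q]^\pm$ of an elliptic curve, taken over all numerators $a$ for a single denominator $q$, become equidistributed modulo $p$ as $q\to\infty$. This was known on average over all $q\leq X$. We prove it for individual $q\leq X$ outside a set of size $O(X^{1/2+\e})$, with a power saving and modulo any power of $p$. In particular, the conjecture holds for almost all prime denominators. The same bound holds for the distribution of the fractions $a/q$ among the cusps of a noncongruence subgroup of the modular group, and it is uniform over the multiples of an arbitrary integer.
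\end{abstract}

\maketitle

\section{Introduction}

Fix an elliptic curve $E/\Q$ of conductor $N$ and an odd prime $p$ for which the Galois module $E[p]$ is irreducible. Let $f$ be the newform of $E$. The \emph{modular symbols} of $E$ are the numbers
$$
[x]^\pm=\frac{\pi i}{\Omega^\pm}\bigg(\int_x^{i\infty}f(z)\,dz\pm\int_{-x}^{i\infty}f(z)\,dz\bigg),\qquad x\in\Q,
$$
where the periods $\Omega^\pm$ are chosen so that, for each sign, the values generate the $\Z_{(p)}$-module $\Z_{(p)}$. The symbols with denominator $q$ are the coefficients of the Mazur--Tate element of conductor $q$ \cite{MT}, and they determine the central values of the twists of $L(E,s)$ by characters of conductor $q$.

In this article, we study how the symbols with one given denominator are distributed modulo powers of $p$. Fix $k\geq1$ and define the discrepancy
$$
\cD(q)=\max_{u\in(\Z/p^k\Z)^2}\bigg|\frac{\#\big\{a\in(\Z/q\Z)^\times:\big([a/q]^+,[a/q]^-\big)\equiv u \bmod p^k\big\}}{\varphi(q)}-\frac1{p^{2k}}\bigg|.
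$$
Mazur and Rubin conjectured, for good ordinary $p$, that each of $[a/q]^+$ and $[a/q]^-$ becomes equidistributed modulo $p$ as $q\to\infty$. The conjecture is recorded in \cite[Conjecture B]{LS}; see also \cite[\S1.3]{HY}, and see \cite{MR} for its archimedean companions. It holds along any sequence of denominators on which $\cD(q)\to0$.

Lee and Sun \cite{LS} and Constantinescu and Nordentoft \cite{CN} proved the averaged form of the conjecture, in which all fractions with denominator at most $X$ are counted together. This parallels the theorem of Petridis and Risager \cite{PR} on the Gaussian distribution of modular symbols. Such an average does not control any single denominator, since biases at different $q$ may cancel. Without averaging, Constantinescu and Nordentoft obtain equidistribution in certain Eisenstein cases. He and Yan \cite{HY} recently showed that, when $q$ is a large power of a fixed prime, every admissible residue occurs at least once. As far as we know, for irreducible $E[p]$ the conjecture had not been proved along any sequence of individual denominators. Our main result proves it outside a set of roughly square-root size.

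\begin{lthm}[Theorem \ref{main}]\label{A}
For every $\e>0$ there is a $\delta>0$ such that
$$
\#\{q\leq X:\cD(q)>q^{-\delta}\}\ll X^{1/2+\e}.
$$
\end{lthm}

Thus the conjecture holds for almost all members of any set containing $\gg X^{\theta}$ integers up to $X$ with $\theta>1/2$, for example the primes. We do not prove it for \emph{every} denominator. However, our bound is uniform over the multiples of any integer, and this gives information about much thinner sets.

\begin{corl}[Corollary \ref{multiples}]\label{B}
There are constants $C,C'>0$ with the following property. For every $0<\eta\leq1$ and every prime power $M$, there is a prime $\ell\leq C\eta^{-C'}$ such that $\cD(\ell M)\leq\eta$.
\end{corl}

\begin{example}
Let $E=X_0(11)$. Theorem \ref{A} applies to every odd prime $p\neq5$. At $p=5$, where $E[p]$ is reducible, its conclusion is false. Indeed, $X_1(11)\to X_0(11)$ is unramified of degree $5$, and if $11\nmid q$ then all reduced fractions $a/q$ are $\Gamma_1(11)$-equivalent. The pairs $([a/q]^+,[a/q]^-)$ therefore lie in one coset of a proper subgroup of $(\Z/5\Z)^2$.
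\end{example}

\begin{remark}\phantom{}
\begin{enumerate}
\item We make no assumption on the reduction of $E$ at $p$ or on $\gcd(q,N)$.
\item If $p\nmid N$, then $\Omega^\pm$ agree with the N\'eron periods up to $p$-adic units (see \cite[\S3]{GV}), and $\cD(q)$ is the same for both normalizations.
\end{enumerate}
\end{remark}

The failure in the example comes from a congruence subgroup, and the next theorem shows that, away from the exceptional denominators, this is the only obstruction. Let $H$ be a subgroup of finite index in $G=\PSL_2(\Z)$ containing $T=\begin{psmallmatrix}1&1\\0&1\end{psmallmatrix}$, and let $\overline H$ be the smallest congruence subgroup containing $H$. For an orbit $\fc=Hx\subseteq\PP^1(\Q)$, put
$$
\overline\fc=\overline Hx,\qquad \pi(\fc)=\frac{[\overline H_x:H_x]}{[\overline H:H]},\qquad \nu(\fc,q)=\#\{a\in(\Z/q\Z)^\times:a/q\in\fc\},
$$
where the subscript denotes a stabilizer, and define $\nu(\overline\fc,q)$ in the same way.

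\begin{lthm}[Theorem \ref{cusps}]\label{C}
There is a constant $B=B(H)$ such that, for all integers $M\geq1$ and all $X\geq1$ and $0<\eta\leq1$,
$$
\#\big\{n\leq X:\ |\nu(\fc,Mn)-\pi(\fc)\nu(\overline\fc,Mn)|\geq\eta Mn\big\}\ll_{H,\e}\eta^{-B}X^{1/2+\e}.
$$
\end{lthm}

The formulation in terms of cusps of noncongruence covers is taken from He and Yan, who conjecture equidistribution for unramified abelian covers along the powers of a prime \cite[Conjecture 1.1]{HY}. In Theorem \ref{C} the cover may be ramified and need not be Galois.

\subsection{Sketch of proof}
The difference in Theorem \ref{C} is a sum $K(q)$ of matrix coefficients of a unitary representation $\rho$ of $G$, with one term for each fraction $a/q$ (Definition \ref{defK}). The representation is \emph{purely noncongruence}: no nonzero vector is fixed by a congruence subgroup. Everything follows from a bound for the large values of such sums.

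\begin{lthm}[Theorem \ref{large}]\label{D}
If $\rho$ is purely noncongruence, then there is a constant $B=B(\rho)$ such that $|K(Mn)|\geq\eta Mn$ for $O(\eta^{-B}X^{1/2+\e})$ integers $n\leq X$, uniformly in $M$ and $\eta$.
\end{lthm}

Take $M=1$ and suppose that $K(q)$ is large for $R$ denominators of size $X$. We apply the Cauchy--Schwarz inequality over intervals of length $D/X^2$. This produces pairs of nearby fractions $a/q$ and $a'/q'$, whose determinant $d$ is essentially at most $D$. Moving one of them to $\infty$ turns the other into a fraction $b/d$ with $q\equiv bq'\bmod d$ (Proposition \ref{positivity}). We detect this congruence by additive characters of conductor $r\mid d$. When $r$ is small compared to $D$, the sum over $d$ has cancellation because of a spectral gap which is uniform in $r$ (Proposition \ref{continuation}). When $r$ is close to $D$ we use the large sieve instead. Both estimates are nontrivial if $D=X^{1/2}$ and $R>X^{1/2+\e}$.

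Several of the ingredients have well-known antecedents. The passage from $(q,q')$ to $d$ is the mechanism behind Rademacher's three-term relation for Dedekind sums \cite{Rad}, and sorting pairs of fractions by determinant is standard in the study of their correlations \cite{BZ}. Twisted Eisenstein series were applied to modular symbols in \cite{PR,CN}, and we continue them by the resolvent method, as in \cite{CdV}. As in \cite{SX}, our spectral gap relies on most congruence representations having large dimension. Finally, combining a uniform spectral gap with a bilinear estimate in order to reach almost all denominators is the strategy of Bourgain and Kontorovich \cite{BK} for Zaremba's conjecture.

\subsection{Outlook}
After normalization, the diagonal in our argument contributes $X/(DR)$ and the large sieve contributes $D/R$. The method therefore gives nothing when $R\leq X^{1/2}$. In particular, it says nothing about the powers of a fixed prime, which are the denominators relevant to Iwasawa theory, although by Corollary \ref{B} it misses them only by a bounded factor.

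\subsection{Notation}
We write $G(m)$, $G_1(m)$ and $G_0(m)$ for the images in $G$ of $\Gamma(m)$, $\Gamma_1(m)$ and $\Gamma_0(m)$. The stabilizer of $\infty$ in $G$ is $G_\infty=\langle T\rangle$. All representations are finite-dimensional and unitary, and inner products are linear in the first variable. Fractions are written in lowest terms with positive denominator, denoted $\den(x)$. A star on a sum restricts it to invertible residue classes, and $e(x)=e^{2\pi ix}$. Implied constants may depend on $\e$ and on the fixed data ($E$, $p$, $k$, $H$, $\rho$), but on nothing else.

\section{Preliminaries}

In this section we define the sums $K(q)$ and collect the facts we need about Laplacians and modular symbols.

\subsection{Sums over cusps}
A representation of $G$ is \emph{congruence} if it is trivial on some $G(m)$. Let $(\rho,V)$ be any representation of $G$ and let $\xi,\xi'\in V$ be fixed by $T$. For $x=\gamma\infty\in\PP^1(\Q)$ put $\xi_x=\rho(\gamma)\xi$. This does not depend on the choice of $\gamma$, and
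\begin{equation}\label{equiv}
\xi_{\gamma x}=\rho(\gamma)\xi_x\qquad(\gamma\in G).
\end{equation}

\begin{definition}\label{defK}
For $q\geq1$, define
$$
K(q)=\sums_{a\bmod q}\langle\xi_{a/q},\xi'\rangle.
$$
\end{definition}

The summand depends only on $a\bmod q$, by \eqref{equiv} and the invariance of $\xi'$ under $T$.

\subsection{Laplacians}\label{laplacians}
Let $H\subseteq G$ have finite index and let $(\tau,U)$ be a representation of $H$. Let $L^2(H,\tau)$ be the space of functions $\Phi:\HH\to U$ on the upper half-plane which satisfy $\Phi(\gamma z)=\tau(\gamma)\Phi(z)$ and are square-integrable over $H\backslash\HH$ for the measure $y^{-2}dx\,dy$. The operator $\Delta=-y^2(\partial_x^2+\partial_y^2)$ is essentially self-adjoint on smooth functions with compact support modulo $H$. Hence its domain consists of all $\Phi\in L^2(H,\tau)$ for which the distribution $\Delta\Phi$ lies in $L^2(H,\tau)$. The bottom of its spectrum is
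$$
\lambda_0(H,\tau)=\inf\|\nabla\Phi\|^2/\|\Phi\|^2,
$$
where $\Phi$ runs over the nonzero locally Lipschitz elements with compact support modulo $H$. We use the following standard facts.
\begin{enumerate}
\item[(L1)] $\lambda_0(H,\tau)=\lambda_0(G,\Ind_H^G\tau)$.
\item[(L2)] The spectrum in $[0,1/4)$ is discrete (see \cite{Ven}). Since an eigenfunction with eigenvalue $0$ is constant, $\lambda_0(H,\tau)>0$ if $\tau$ has no nonzero invariant vector.
\item[(L3)] If $\sigma$ is a congruence representation with no nonzero invariant vector, then $\lambda_0(G,\sigma)\geq3/16$.
\end{enumerate}
Fact (L3) is Selberg's theorem \cite{Sel}, applied to the coordinates of $\Phi$. These are functions on $G(m)\backslash\HH$ of mean zero, because the mean of $\Phi$ is an invariant vector.

\subsection{Modular symbols}
Put $\mm(x)=([x]^+,[x]^-)\in\Z_{(p)}^2$ and $\mm(\infty)=0$. The invariance of $f(z)\,dz$ gives
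$$
\mm(\gamma x)=\mm(x)+c(\gamma)\qquad(\gamma\in G_0(N),\ x\in\PP^1(\Q)),
$$
where $c(\gamma)=\mm(\gamma\infty)$ is a homomorphism.

\begin{lemma}\label{surj}
The map $c:G_1(N)\to(\Z/p^k\Z)^2$ is surjective.
\end{lemma}
\begin{proof}
We first claim that there is a prime $\ell\equiv1\bmod N$ with $a_\ell(f)\not\equiv\ell+1\bmod p$. Suppose not. By the Chebotarev and Brauer--Nesbitt theorems, the restriction of $E[p]$ to $\operatorname{Gal}(\overline\Q/\Q(\mu_N))$ has a trivial constituent. This restriction is semisimple by Clifford's theorem, so it has nonzero invariants. They form a Galois-stable subspace and hence are all of $E[p]$. The image of Galois is then abelian, so it preserves the two eigenlines of complex conjugation. This contradicts irreducibility.

For such an $\ell$, the Hecke relation reads
$$
(\ell+1-a_\ell(f))\,\mm(x)=\big(\mm(x)-\mm(\ell x)\big)+\sum_{b=0}^{\ell-1}\Big(\mm(x)-\mm\Big(\frac{x+b}{\ell}\Big)\Big).
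$$
If $x=a/q$, then the pairs (numerator, denominator) of $\ell x$ and $(x+b)/\ell$ are congruent modulo $N$ to $(a,q)$ and $(a+bq,q)$. These cusps are therefore $G_1(N)$-equivalent to $x$. It follows that every $\mm(x)$ lies in the $\Z_{(p)}$-span of $c(G_1(N))$. Since $\mm(-x)=([x]^+,-[x]^-)$ and $p$ is odd, the values of $\mm$ span $\Z_{(p)}^2$.
\end{proof}

\section{Twisted Dirichlet series}\label{series}

Throughout \S\S\ref{series}--\ref{largesection}, we fix a purely noncongruence representation $(\rho,V)$ and unit vectors $\xi,\xi'\in V$ fixed by $T$. For an even Dirichlet character $\psi$ modulo $m$, not necessarily primitive, define
$$
Z_m(\psi,z)=\sum_{\substack{d\geq1\\ m\mid d}}\frac1{d^{1+z}}\sums_{b\bmod d}\psi(b)\langle\xi_{b/d},\xi\rangle,\qquad\re z>1.
$$
The goal of this section is to continue $Z_m(\psi,z)$ past the line $\re z=1$ with no loss in $m$. We regard $\psi$ as the character $\begin{psmallmatrix}b&*\\ *&*\end{psmallmatrix}\mapsto\psi(b)$ of $G_0(m)$.

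\subsection{A uniform spectral gap}

\begin{proposition}\label{gap}
There is a constant $\lambda\in(0,1/4]$, depending only on $\rho$, such that $\lambda_0(G_0(m),\rho\otimes\psi)\geq\lambda$ for all $m$ and $\psi$.
\end{proposition}
\begin{proof}
We have $\Ind(\rho\otimes\psi)=\rho\otimes\Ind\psi$, and $\Ind\psi$ is congruence. By (L1), it suffices to bound $\lambda_0(G,\rho\otimes\sigma)$ from below as $\sigma$ runs over the irreducible congruence representations. Let $r=\dim\rho$ and $n=\dim\sigma$.

By Lemma \ref{finitelymany}, only finitely many $\sigma$ have $n<2r$. If $\sigma$ is trivial on $G(m')$, then the restriction of $\rho\otimes\sigma$ to $G(m')$ is a sum of copies of that of $\rho$, and so has no nonzero invariant vector. Thus (L2) handles these $\sigma$.

Now suppose $n\geq2r$. Realize $\rho\otimes\sigma$ on $n\times r$ matrices with the Hilbert--Schmidt norm, with $\gamma$ acting by $A\mapsto\sigma(\gamma)A\rho(\gamma)^t$. The map $J$ of Lemma \ref{matrix} intertwines this action with conjugation by $\sigma$ on the $n\times n$ matrices of trace zero. The latter representation is congruence and, by Schur's lemma, has no nonzero invariant vector. For a test function $\Phi\in L^2(G,\rho\otimes\sigma)$ as in \S\ref{laplacians}, Lemma \ref{matrix} and (L3) give
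$$
9\|\nabla\Phi\|^2\geq\|\nabla(J\circ\Phi)\|^2\geq\frac3{16}\|J\circ\Phi\|^2\geq\frac3{32r}\|\Phi\|^2.
$$
Hence $\lambda_0(G,\rho\otimes\sigma)\geq1/(96r)$.
\end{proof}

\subsection{Analytic continuation}
Fix $\lambda$ as in Proposition \ref{gap}.

\begin{proposition}\label{continuation}
The function $Z_m(\psi,z)$ extends holomorphically to a neighborhood of $\re z\geq1-\lambda$. For $1-\lambda\leq\re z\leq3$ we have, uniformly in $m$ and $\psi$,
$$
Z_m(\psi,z)\ll(1+|z|)^2\,m^{-\re z}.
$$
\end{proposition}
\begin{proof}
Let $\tau=\rho\otimes\psi$. For a function $\phi$ on $(0,\infty)$ and $w=x+iy\in\HH$, define
\begin{align*}
P[\phi](w)&=\sum_{\gamma\in G_0(m)/G_\infty}\phi(\im\gamma^{-1}w)\,\tau(\gamma)\xi\\
&=\phi(y)\xi+\sum_{\substack{b/d\in\Q\\ m\mid d}}\psi(b)\,\phi\Big(\frac y{|dw-b|^2}\Big)\xi_{b/d}.
\end{align*}
When this converges absolutely and locally uniformly,
\begin{multline}\label{constant}
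\int_0^1\langle P[\phi](x+iy),\xi\rangle\,dx\\
=\phi(y)+\sum_{m\mid d}\ \sums_{b\bmod d}\psi(b)\langle\xi_{b/d},\xi\rangle\int_\R\phi\Big(\frac y{d^2(x^2+y^2)}\Big)dx.
\end{multline}
If $y>1/m$, then the argument of $\phi$ in the last integral is at most $1/(m^2y)<1/m$. This observation is the source of the uniformity in $m$.

For bounded $\phi$ of compact support and $\Phi\in L^2(G_0(m),\tau)$, unfolding gives
\begin{equation}\label{unfold}
\langle\Phi,P[\phi]\rangle=\int_0^\infty\int_0^1\langle\Phi(x+iy),\xi\rangle\,\overline{\phi(y)}\,\frac{dx\,dy}{y^2}.
\end{equation}
In particular, if $\phi$ is supported in $[1/m,3/m]$, then \eqref{constant} and \eqref{unfold} show that
\begin{equation}\label{norm}
\|P[\phi]\|^2=\int_0^\infty|\phi(y)|^2\,\frac{dy}{y^2}\leq m\sup|\phi|^2.
\end{equation}

Fix a smooth function $u$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Put
$$
\phi_s(y)=u(my)y^s,\qquad \alpha_s=(\Delta-s(1-s))\phi_s,\qquad \beta_s(y)=y^s\mathbf 1_{[2/m,3/m]}(y).
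$$
Explicitly, $\alpha_s(y)=-\big((my)^2u''(my)+2s\,my\,u'(my)\big)y^s$, which is supported in $[1/m,2/m]$. The vectors $P[\alpha_s]$ and $P[\beta_s]$ are entire functions of $s$. For $0\leq\re s\leq2$, equation \eqref{norm} gives
\begin{equation}\label{norms}
\|P[\alpha_s]\|\ll(1+|s|)\,m^{1/2-\re s},\qquad\|P[\beta_s]\|\ll m^{1/2-\re s}.
\end{equation}

Suppose $\re s>1$. Then $P[\phi_s]$ is bounded. Indeed, it is majorized by the $G$-invariant function $\sum_{\gamma\in G/G_\infty}|\phi_s(\im\gamma^{-1}w)|$, which is bounded on the standard fundamental domain by comparison with the classical Eisenstein series minus its term $y^{\re s}$. Moreover $(\Delta-s(1-s))P[\phi_s]=P[\alpha_s]$, so
$$
P[\phi_s]=(\Delta-s(1-s))^{-1}P[\alpha_s].
$$
For $y\geq2/m$ and $\phi=\phi_s$, the right side of \eqref{constant} equals
$$
\sqrt\pi\,\frac{\Gamma(s-1/2)}{\Gamma(s)}\,Z_m(\psi,2s-1)\,y^{1-s}.
$$
Pairing with $P[\beta_{\bar s}]$ and using \eqref{unfold}, we obtain
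\begin{equation}\label{resolvent}
Z_m(\psi,2s-1)=\frac{\Gamma(s)}{\sqrt\pi\log(3/2)\,\Gamma(s-1/2)}\big\langle(\Delta-s(1-s))^{-1}P[\alpha_s],\,P[\beta_{\bar s}]\big\rangle.
\end{equation}

Now let $\re s\geq1-\lambda/2$ and $t=\im s$. Then $s(1-s)$ has real part at most $\lambda/2+t^2$ and imaginary part of absolute value at least $3|t|/4$. Considering separately the cases $t^2\leq\lambda/4$ and $t^2>\lambda/4$, we see that $s(1-s)$ has distance at least $\lambda/4$ from $[\lambda,\infty)$. By Proposition \ref{gap}, the resolvent in \eqref{resolvent} is holomorphic near $s$ and has norm at most $4/\lambda$ at $s$. The result follows from \eqref{norms} and Stirling's formula, with $z=2s-1$.
\end{proof}

\section{Large values}\label{largesection}

In this section we prove Theorem \ref{D}. Two elementary lemmas used along the way are proved in Appendix \ref{appendix}.

\subsection{A positivity inequality}
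Let $g(u)=e^{-\pi u^2}$.

\begin{proposition}\label{positivity}
Let $M\geq1$ and $Y>0$, and let $(w_q)_{q\geq1}$ be complex numbers supported on finitely many multiples of $M$. Then
$$
\frac1Y\Big|\sum_qw_qK(q)\Big|^2\leq\sum_qq|w_q|^2+\cS,
$$
where
$$
\cS=\sum_{\substack{d\geq1\\ M\mid d}}\ \sums_{b\bmod d}\langle\xi_{b/d},\xi\rangle\sum_\pm\ \sum_{q\equiv\pm bq'\bmod d}w_q\overline{w_{q'}}\,g\Big(\frac{Yd}{qq'}\Big).
$$
\end{proposition}
\begin{proof}
Let $g_0(u)=\sqrt2\,e^{-2\pi u^2}$, so that $\int_\R g_0=1$ and $g_0*g_0=g$. Give $\C[\PP^1(\Z/M\Z)]$ the inner product for which the points form an orthonormal basis, and let $\delta_x$ be the basis vector given by the reduction of $x\in\PP^1(\Q)$. Thus $\langle\delta_{a/m},\delta_{a'/m'}\rangle$ is $1$ if $M\mid a'm-am'$ and is $0$ otherwise. For $j\geq1$, put $Y_j=Y/j^2$ and
$$
\Theta_j(u)=\sum_{x\in\Q}w_{j\den(x)}\,g_0\big(Y_j(u-x)\big)\,\xi_x\otimes\delta_x,\qquad I_j=Y_j\int_0^1\|\Theta_j(u)\|^2du.
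$$
Only finitely many $\Theta_j$ are nonzero. Every fraction occurring in $\Theta_1$ has $\delta_x=\delta_\infty$, so
$$
\int_0^1\langle\Theta_1(u),\xi'\otimes\delta_\infty\rangle\,du=\frac1Y\sum_qw_qK(q).
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\frac1Y\Big|\sum_qw_qK(q)\Big|^2\leq I_1\leq\sum_{j\geq1}I_j.
\end{equation}
(The terms with $j>1$ are added in order to remove a coprimality condition.)

Expanding the square and unfolding the integral gives
$$
I_j=\sum_{(x,x')\in\Q^2/\Z}w_{j\den(x)}\overline{w_{j\den(x')}}\;g\big(Y_j(x-x')\big)\langle\xi_x,\xi_{x'}\rangle\langle\delta_x,\delta_{x'}\rangle,
$$
where $\Z$ acts by simultaneous translation. After summing over $j$, the terms with $x=x'$ contribute
$$
\sum_q|w_q|^2\sum_{m\mid q}\varphi(m)=\sum_qq|w_q|^2.
$$

For the terms with $x<x'$ we use the bijection $(j,x,x')\mapsto(d,b,q,q')$ of Lemma \ref{pairs}. Under this bijection $Y_j(x'-x)=Yd/(qq')$, and $\langle\xi_x,\xi_{x'}\rangle=\langle\xi_{b/d},\xi\rangle$ by \eqref{equiv}. The factor $\langle\delta_x,\delta_{x'}\rangle$ imposes $M\mid d$. These terms therefore give the part of $\cS$ with the sign $+$.

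The terms with $x>x'$ give its complex conjugate. If $\gamma\infty=b/d$, then $\gamma^{-1}\infty=-\bar b/d$ with $b\bar b\equiv1\bmod d$. Hence $\overline{\langle\xi_{b/d},\xi\rangle}=\langle\xi_{-\bar b/d},\xi\rangle$. Replacing $b$ by $-\bar b$ and interchanging $q$ and $q'$, we see that this conjugate is the part of $\cS$ with the sign $-$. The result now follows from \eqref{CS}.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

\begin{theorem}\label{large}
For all integers $M\geq1$ and all $X\geq1$ and $0<\eta\leq1$, we have
$$
\#\{n\leq X:|K(Mn)|\geq\eta Mn\}\ll\eta^{-2/\lambda}X^{1/2+\e}.
$$
\end{theorem}
\begin{proof}
By dyadic decomposition, it suffices to prove this bound for the cardinality $R$ of
$$
\cE=\{n\in\Z\cap[X,2X):|K(Mn)|\geq\eta Mn\}.
$$
Assume $R\geq1$. For $n\in\cE$ choose $w_{Mn}$ of absolute value $1$ with $w_{Mn}K(Mn)=|K(Mn)|$, and let all other $w_q$ be zero. Put $D=X^{1/2}$ and $Y=MX^2/D$. Since $\sum_q w_qK(q)\geq\eta MXR$, Proposition \ref{positivity} gives
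\begin{equation}\label{start}
\eta^2MDR^2\leq2MXR+|\cS|.
\end{equation}

\smallskip
\noindent\emph{Step 1: separation of variables.}
In $\cS$, write $q=Mn$, $q'=Mn'$ and $d=Ml$. The congruence becomes $n\equiv\pm bn'\bmod l$. By Mellin inversion,
$$
g\Big(\frac{Yd}{qq'}\Big)=\frac1{2\pi i}\int_{(3)}\widetilde g(z)\Big(\frac Dl\Big)^z\Big(\frac nX\Big)^z\Big(\frac{n'}X\Big)^zdz,\qquad\widetilde g(z)=\frac{\Gamma(z/2)}{2\pi^{z/2}}.
$$
Define
$$
W_z(\theta)=\sum_{n\in\cE}w_{Mn}\Big(\frac nX\Big)^ze(n\theta),\qquad N_r(z)=\sums_{h\bmod r}|W_z(h/r)|^2.
$$
By the orthogonality of additive characters, and then of multiplicative characters,
\begin{align*}
\sum_\pm\sum_{n\equiv\pm bn'\bmod l}w_{Mn}\overline{w_{Mn'}}\Big(\frac{nn'}{X^2}\Big)^z
&=\frac1l\sum_{r\mid l}\sum_\pm\ \sums_{h\bmod r}W_z\Big(\frac hr\Big)\overline{W_{\bar z}\Big(\frac{\pm bh}r\Big)}\\
&=\frac1l\sum_{r\mid l}\ \sum_{\substack{\psi\bmod r\\ \psi\text{ even}}}\kappa_r(\psi,z)\psi(b),
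\end{align*}
where
$$
\kappa_r(\psi,z)=\frac2{\varphi(r)}\bigg(\sums_{h\bmod r}\psi(h)W_z(h/r)\bigg)\overline{\bigg(\sums_{h\bmod r}\psi(h)W_{\bar z}(h/r)\bigg)}.
$$
The function $\kappa_r(\psi,z)$ is entire in $z$, and Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{\psi\bmod r}|\kappa_r(\psi,z)|\leq N_r(z)+N_r(\bar z).
\end{equation}
Since $l^{-1-z}=M^{1+z}d^{-1-z}$, we obtain
\begin{equation}\label{integral}
\cS=\sum_{r\geq1}\frac1{2\pi i}\int_{(3)}\widetilde g(z)D^zM^{1+z}\sum_{\substack{\psi\bmod r\\ \psi\text{ even}}}\kappa_r(\psi,z)Z_{Mr}(\psi,z)\,dz,
\end{equation}
where $\psi$ is viewed as a character modulo $Mr$ in the last factor. The rearrangement is justified by absolute convergence, since $\sum_{r\mid l}N_r(z)\ll lR^2$ on the line $\re z=3$.

\smallskip
\noindent\emph{Step 2: the spectral gap.}
For $r\leq D$ we move the line of integration in \eqref{integral} to $\re z=1-\lambda$. For $r>D$ we leave it at $\re z=3$. On either line, Proposition \ref{continuation} and \eqref{parseval} bound the integrand by a constant times
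$$
M\,|\widetilde g(z)|(1+|z|)^2\,(D/r)^{\re z}\big(N_r(z)+N_r(\bar z)\big).
$$
The function $|\widetilde g(z)|(1+|z|)^2$ is integrable on both lines, so
\begin{equation}\label{twosums}
\frac{|\cS|}M\ll\sup_{\re z=1-\lambda}\ \sum_{r\leq D}\Big(\frac Dr\Big)^{1-\lambda}N_r(z)+\sup_{\re z=3}\ \sum_{r>D}\Big(\frac Dr\Big)^3N_r(z).
\end{equation}

\smallskip
\noindent\emph{Step 3: the large sieve.}
On these lines the coefficients of $W_z$ have absolute value at most $8$. For $Q\geq1$, Lemma \ref{sieve} gives
$$
\sum_{Q\leq r<2Q}N_r(z)\ll Q^2R+\min(XR,\,QX^\e R^2).
$$
In the second sum of \eqref{twosums} we bound the minimum by $XR$ and sum over $Q=2^iD$ with $i\geq0$. The result is $O(D^2R+XR)=O(XR)$. In the first sum we bound the minimum by $(XR)^\lambda(QX^\e R^2)^{1-\lambda}$. The block $Q\leq r<2Q$ then contributes
$$
\ll D^{1-\lambda}Q^{1+\lambda}R+D^{1-\lambda}X^{\lambda+\e}R^{2-\lambda}.
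$$
Summing over the powers of two $Q\leq D$, we find that
$$
|\cS|\ll MXR+MD^{1-\lambda}X^{\lambda+2\e}R^{2-\lambda}.
$$
Inserting this into \eqref{start} and dividing by $MDR^2$ gives
$$
\eta^2\ll\frac{X^{1/2}}R+X^{2\e}\bigg(\frac{X^{1/2}}R\bigg)^\lambda.
$$
Hence $R\ll\eta^{-2/\lambda}X^{1/2+2\e/\lambda}$. As $\e$ is arbitrary, this completes the proof.
\end{proof}

\section{Equidistribution}

\subsection{Cusps of noncongruence subgroups}
We resume the notation of Theorem \ref{C}.

\begin{theorem}\label{cusps}
Let $H\subseteq G$ have finite index and contain $T$, and let $\fc$ be an $H$-orbit in $\PP^1(\Q)$. There is a constant $B=B(H)>0$ such that, for all integers $M\geq1$ and all $X\geq1$ and $0<\eta\leq1$,
$$
\#\big\{n\leq X:\ |\nu(\fc,Mn)-\pi(\fc)\nu(\overline\fc,Mn)|\geq\eta Mn\big\}\ll\eta^{-B}X^{1/2+\e}.
$$
\end{theorem}
\begin{proof}
Let $G$ act by right translation on the space $U$ of functions on $H\backslash G$, with the inner product given by counting measure. Let $U_0$ be the subrepresentation of left $\overline H$-invariant functions, and let $(\rho,V)$ be its orthogonal complement. Since $G(m)$ is normal in $G$, a vector of $U$ fixed by $G(m)$ is left invariant under $HG(m)\supseteq\overline H$, and so lies in $U_0$. Thus $\rho$ is purely noncongruence.

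Let $v$ be the indicator function of $\{\gamma\in G:\gamma\infty\in\fc\}$, and let $v'$ be that of $H$. Both are fixed by $T$. For $x\in\fc$, the cosets $Hh\subseteq\overline H$ with $hx\in\fc$ are those contained in $H\overline H_x$, and there are $[\overline H_x:H_x]$ of them. The projection of $v$ to $U_0$ is therefore $\pi(\fc)$ times the indicator function of $\{\gamma:\gamma\infty\in\overline\fc\}$.

Let $\xi$ and $\xi'$ be the projections of $v$ and $v'$ to $V$. For $x=\gamma\infty$ we have
$$
\langle\xi_x,\xi'\rangle=\langle\rho(\gamma)\xi,v'\rangle=\xi(\gamma)=\mathbf 1_\fc(x)-\pi(\fc)\mathbf 1_{\overline\fc}(x).
$$
Hence $K(q)=\nu(\fc,q)-\pi(\fc)\nu(\overline\fc,q)$. If $\xi$ or $\xi'$ is zero, there is nothing to prove. Otherwise we rescale them to unit vectors and apply Theorem \ref{large}.
\end{proof}

\subsection{Modular symbols}
We use the theorem of Fricke and Wohlfahrt \cite{Woh}: a congruence subgroup of $G$ which contains every conjugate of $T^N$ contains $G(N)$.

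\begin{proposition}\label{abelian}
Let $A$ be a finite abelian group and let $c:G_1(N)\to A$ be a surjective homomorphism. Suppose that $\mm:\PP^1(\Q)\to A$ satisfies $\mm(\gamma x)=\mm(x)+c(\gamma)$ for all $\gamma\in G_1(N)$ and all $x$. Put
$$
\operatorname{err}(q)=\max_{u\in A}\bigg|\#\{a\in(\Z/q\Z)^\times:\mm(a/q)=u\}-\frac{\varphi(q)}{\#A}\bigg|.
$$
Then there is a constant $B>0$ such that, for all integers $M\geq1$ and all $X\geq1$ and $0<\eta\leq1$,
$$
\#\{n\leq X:\operatorname{err}(Mn)\geq\eta Mn\}\ll_{c,\e}\eta^{-B}X^{1/2+\e}.
$$
\end{proposition}
\begin{proof}
Let $H=\ker c$. By the relation between $\mm$ and $c$, this group contains every element of $G_1(N)$ that fixes a cusp. In particular, it contains $T$ and all conjugates of $T^N$. By the theorem of Fricke and Wohlfahrt, $\overline H$ contains $G(N)\langle T\rangle=G_1(N)$, so $\overline H=G_1(N)$.

Each $G_1(N)$-orbit in $\PP^1(\Q)$ is thus a union of $\#A$ orbits $\fc$ of $H$, each with $\pi(\fc)=1/\#A$. The function $\mm$ is constant on each of these, and takes each value in $A$ on exactly one of them. The expression inside the absolute value is therefore
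$$
\sum_{\fc:\ \mm(\fc)=u}\big(\nu(\fc,q)-\pi(\fc)\nu(\overline\fc,q)\big).
$$
There are finitely many orbits $\fc$, so the result follows from Theorem \ref{cusps}.
\end{proof}

\begin{remark}
Choose a representative $x_0$ in each $G_1(N)$-orbit of cusps. For $x$ in that orbit, let $\mm(x)$ be the class of a path from $x_0$ to $x$ in $A=H_1(X_1(N),\Z/m\Z)$. Proposition \ref{abelian} applies to this function for all $N$ and $m$, with no hypothesis on Galois representations.
\end{remark}

We now return to the elliptic curve $E$. By Lemma \ref{surj}, Proposition \ref{abelian} applies to $\mm(x)=([x]^+,[x]^-)\bmod p^k$, and in this case $\operatorname{err}(q)=\varphi(q)\cD(q)$. Let $B$ be the resulting constant.

\begin{theorem}\label{main}
For every $\e>0$ there is a $\delta>0$ such that
$$
\#\{q\leq X:\cD(q)>q^{-\delta}\}\ll X^{1/2+\e}.
$$
\end{theorem}
\begin{proof}
Let $\delta=\e/(4B)$, and choose $c_0\in(0,1]$ such that $\varphi(q)\geq c_0q^{1-\delta}$ for all $q$. If $q\leq X$ and $\cD(q)>q^{-\delta}$, then $\operatorname{err}(q)\geq c_0X^{-2\delta}q$. Now apply Proposition \ref{abelian} with $M=1$, $\eta=c_0X^{-2\delta}$, and $\e/2$ in place of $\e$.
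\end{proof}

\begin{corollary}\label{multiples}
There is a constant $C>0$ such that, for every $0<\eta\leq1$ and every prime power $M$, some prime $\ell\leq C\eta^{-4B}$ satisfies $\cD(\ell M)\leq\eta$.
\end{corollary}
\begin{proof}
Suppose that $X\geq2$ and that $\cD(\ell M)>\eta$ for all primes $\ell\leq X$. Since $\varphi(\ell M)\geq\ell M/4$, each of these primes satisfies $\operatorname{err}(\ell M)\geq\eta\ell M/4$. Proposition \ref{abelian} then gives $X/\log X\ll\eta^{-B}X^{2/3}$, so $X\ll\eta^{-4B}$.
\end{proof}

\appendix
\section{Lemmas}\label{appendix}

\begin{lemma}\label{finitelymany}
For each $n$, there are only finitely many isomorphism classes of congruence representations of $G$ of dimension at most $n$.
\end{lemma}
\begin{proof}
Such a representation gives a continuous representation of $\SL_2(\widehat\Z)$ with finite image. By Jordan's theorem, it is trivial on the commutator subgroup of an open subgroup whose index is bounded in terms of $n$. The group $\SL_2(\widehat\Z)$ is topologically finitely generated, so there are only finitely many such open subgroups. They all contain a single principal congruence subgroup $\prod_\ell U_\ell$.

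The closed commutator subgroup of $U_\ell$ is open for every $\ell$, because the Lie algebra $\mathfrak{sl}_2(\Q_\ell)$ is perfect. It equals $\SL_2(\Z_\ell)$ whenever $\ell\geq5$ and $U_\ell=\SL_2(\Z_\ell)$. All the representations in question therefore factor through one finite group.
\end{proof}

\begin{lemma}\label{matrix}
Let $n\geq2r$. For an $n\times r$ complex matrix $A\neq0$ with Hilbert--Schmidt norm $\|A\|$, put
$$
J(A)=\frac{AA^*}{\|A\|}-\frac{\|A\|}nI,
$$
and put $J(0)=0$. Then $J(A)$ has trace zero, $\|J(A)\|^2\geq\|A\|^2/(2r)$, and $J$ is $3$-Lipschitz.
\end{lemma}
\begin{proof}
The matrix $AA^*/\|A\|$ is positive semidefinite, with trace $\|A\|$ and rank at most $r$. Its squared norm is therefore at least $\|A\|^2/r$. Since $J(A)$ is its orthogonal projection to the matrices of trace zero, $\|J(A)\|^2\geq(1/r-1/n)\|A\|^2$. The derivative of $AA^*/\|A\|$ in a direction $A'$ has norm at most $2\|A'\|+\|A'\|$. As $J$ is continuous at $0$, the last claim follows.
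\end{proof}

\begin{lemma}\label{pairs}
There is a bijection between
\begin{enumerate}
\item triples $(j,x,x')$, where $j\geq1$ is an integer and $x<x'$ are rational numbers taken modulo simultaneous translation by $\Z$, and
\item quadruples $(d,b,q,q')$, where $d,q,q'\geq1$ are integers, $b\in(\Z/d\Z)^\times$, and $q\equiv bq'\bmod d$.
\end{enumerate}
If $x=a/m$ and $x'=a'/m'$, then $q=jm$, $q'=jm'$ and $d=a'm-am'$. Moreover, $(x,x')=(\gamma(b/d),\gamma\infty)$ for some $\gamma\in G$.
\end{lemma}
\begin{proof}
Given $(j,x,x')$, choose $\gamma=\begin{psmallmatrix}a'&*\\ m'&t\end{psmallmatrix}\in\SL_2(\Z)$. Then
$$
\gamma^{-1}\begin{pmatrix}a\\ m\end{pmatrix}=\begin{pmatrix}b\\ d\end{pmatrix}
$$
with $d=a'm-am'\geq1$ and $\gcd(b,d)=1$. Replacing $\gamma$ by $\gamma T^i$ changes $b$ by $-id$, so there is a unique choice of $\gamma$ with $0\leq b<d$. The second row gives $m=bm'+td$, whence $q\equiv bq'\bmod d$. Translating $(x,x')$ multiplies $\gamma$ on the left by a power of $T$ and does not change the quadruple.

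Conversely, let $(d,b,q,q')$ be given, with $0\leq b<d$. The integer vector $\big(q',(q-bq')/d\big)$ can be written uniquely as $j(m',t)$ with $j\geq1$ and $\gcd(m',t)=1$. The bottom row $(m',t)$ determines $\gamma\in\SL_2(\Z)$ up to left multiplication by a power of $T$. Put $x=\gamma(b/d)$ and $x'=\gamma\infty$. Their denominators are $bm'+td=q/j$ and $m'=q'/j$, and $x'-x=dj^2/(qq')>0$. The two constructions are inverse to each other.
\end{proof}

\begin{lemma}\label{sieve}
Let $X,Q\geq1$, let $\cE$ be a set of $R$ integers in $[X,2X)$, and let $W(\theta)=\sum_{n\in\cE}c_ne(n\theta)$ with $|c_n|\leq1$. Then
$$
\sum_{Q\leq r<2Q}\ \sums_{h\bmod r}|W(h/r)|^2\ll Q^2R+\min(XR,\,QX^\e R^2).
$$
\end{lemma}
\begin{proof}
The large sieve inequality \cite[Chapter 7]{IK} bounds the left side by a constant times $(Q^2+X)\sum_n|c_n|^2\leq(Q^2+X)R$. For the other bound, drop the condition that $h$ be invertible. The inner sum is then at most $r\cdot\#\{(n,n')\in\cE^2:r\mid n-n'\}$. After summing over $r$, the pairs with $n=n'$ contribute $O(Q^2R)$. Each of the other pairs contributes at most $2Q$ times the number of divisors of $|n-n'|$, and this number is $O(X^\e)$.
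\end{proof}

\end{document}
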